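\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\def\F{{\mathbb F}}
\def\K{{\mathbb K}}
\def\E{{\mathbb E}}
\def\cC{{\mathcal C}}
\def\cE{{\mathcal E}}
\def\cG{{\mathcal G}}
\def\cP{{\mathcal P}}
\def\cT{{\mathcal T}}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\eps{\varepsilon}

\begin{document}
\title{Korobov's system of congruences modulo primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Vinogradov's system of $k$ congruences modulo a prime $q$, with variables in an interval of length at least $q^{1/m}$, has the expected number of solutions once there are $C(m)k$ variables. This is the correct order in $k$, and it replaces the order $k^2$ supplied by Vinogradov's mean value theorem. The result is uniform for all degrees $k$ up to a small power of $q$.
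\end{abstract}
\maketitle

\section{Introduction}
A central question about the sums
\begin{align}
\label{eq:sums}
\sum_{M<n\le M+N}e_q(f(n)), \qquad e_q(z)=e^{2\pi iz/q},
\end{align}
is how the available estimates deteriorate as the degree $k$ of the polynomial $f$ grows. Their even moments, taken over all $f$ of degree at most $k$, are determined by the number $J_{r,k}(N;q)$ of solutions to
\begin{align}
\label{eq:system}
x_1^j+\dots+x_r^j\equiv x_{r+1}^j+\dots+x_{2r}^j \pmod q,\qquad j=1,\dots,k,
\end{align}
with $1\le x_1,\dots,x_{2r}\le N$. The problem of estimating $J_{r,k}(N;q)$ goes back to Korobov and was studied by Karatsuba~\cite{Kar}, see also~\cite{Ke}. The diagonal solutions and the Cauchy--Schwarz inequality give
$$J_{r,k}(N;q)\ge \max\Bigl\{N^r,\ N^{2r}\prod_{j=1}^k\min(rN^j,q)^{-1}\Bigr\},$$
and one asks how large $r$ must be for the matching upper bound
\begin{align}
\label{eq:goal}
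J_{r,k}(N;q)\ll N^{2r}\prod_{j=1}^k\min(N^j,q)^{-1}.
\end{align}
When $N$ is about $q^{1/m}$ and $k\ge m$, the diagonal solutions show that it is necessary to have
\begin{align}
\label{eq:necessary}
r\ge mk-m(m-1)/2.
\end{align}

Suppose $q$ is prime. For $N\ge q^{1/2+\eps}$ the Weil bound gives~\eqref{eq:goal} with $r$ of order $k/\eps$. For shorter intervals Kerr~\cite[Lemma~3]{Ke} lifts~\eqref{eq:system} to the integers and applies the main conjecture in Vinogradov's mean value theorem, proved by Wooley~\cite{Wo} for $k=3$ and by Bourgain, Demeter and Guth~\cite{BDG} in general. This gives~\eqref{eq:goal}, up to a factor $N^{o(1)}$, for $r\ge k(k+1)/2$. From this Kerr deduces that, for $q\nmid a$ and $N\le q^{1/2+1/(k^{1/2}+1)}$,
\begin{align}
\label{eq:kerr}
\Bigl|\sum_{M<n\le M+N}e_q(an^k)\Bigr|\le \Bigl(\frac{q^{1/(k-2)^{1/2}}}{N}\Bigr)^{2/k(k+1)}Nq^{o(1)}.
\end{align}
The lifted system really does need $r$ of order $k^2$, so this approach cannot come near~\eqref{eq:necessary}. The analogue of~\eqref{eq:system} for arbitrary subsets of finite fields has recently been studied by Lewko~\cite{Le2}.

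In this paper we prove~\eqref{eq:goal} for $r\ge C(m)k$, by bounding the number of $f$ for which~\eqref{eq:sums} is large. Sums of translates and dilates of such polynomials often give large values again. We show that these operations enlarge a set of polynomials so quickly that the set must have been small. The main step, Lemma~\ref{lem:long}, shows that $\ell$ summands multiply the logarithm of the size of a small set by a constant multiple of $\ell$. We prove it with the translations and dilations treated as indeterminates, and then specialise by a degree count.

Several ingredients come from earlier work. The shift by $uv$ is Vinogradov's, and adding about $k$ shifted copies of the phase is the device behind~\eqref{eq:kerr}. Playing the additive structure of large values against a growth estimate is the strategy of Bourgain, Glibichuk and Konyagin~\cite{BGK}. Our regular sets are modelled on the regular trees used by Bourgain~\cite{Bo}. The use of the polynomial method for growth in $\F_q$ was suggested by the incidence theorems of Lewko~\cite{Le1} and Miao and Xie~\cite{MX}, although we do not apply them. Lemma~\ref{lem:jets} adapts an argument with differential equations from the list decoding of multiplicity codes, see Kopparty~\cite{Ko}.

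\section{Main Results}
\begin{theorem}
\label{thm:main}
For every integer $m\ge1$ there are constants $C,c>0$ with the following property. Let $q$ be prime and let $N$ and $k$ be integers with
\begin{align}
\label{eq:range}
q^{1/m}\le N\le q,\qquad m<k\le q^{c}.
\end{align}
Then for every integer $r\ge Ck$ we have
$$1\le \frac{J_{r,k}(N;q)}{q^{m-k}J_{r,m}(N;q)}\le 1+\frac1q,$$
and~\eqref{eq:goal} holds with an implied constant depending only on $m$.
\end{theorem}
By~\eqref{eq:necessary} the order of $r$ in $k$ is best possible. Let $\cP_k$ be the set of polynomials in $\F_q[X]$ of degree at most $k$ with zero constant term. We deduce Theorem~\ref{thm:main} from the following moment estimate. Here and in the corollaries, $q$ is prime and $C,c>0$ depend only on $m$.

\begin{theorem}
\label{thm:moment}
If~\eqref{eq:range} holds, $M$ is an integer and $s\ge Ck$, then
$$\sum_{\substack{f\in\cP_k\\ \deg f>m}}\Bigl|\sum_{M<n\le M+N}e_q(f(n))\Bigr|^{s}\le N^{s}q^{-cs/k}.$$
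\end{theorem}

\begin{cor}
\label{cor:HK}
Suppose~\eqref{eq:range} holds and $s\ge Ck$ is an integer. For any integers $M,\lambda_{m+1},\dots,\lambda_k$, the system
$$x_1^j+\dots+x_s^j\equiv\lambda_j\pmod q,\qquad j=m+1,\dots,k,$$
has $(1+\vartheta/q)N^sq^{m-k}$ solutions with $M<x_i\le M+N$, where $|\vartheta|\le1$.
\end{cor}

\begin{cor}
\label{cor:point}
If~\eqref{eq:range} holds and $f\in\F_q[X]$ has degree $k$, then the sum~\eqref{eq:sums} is at most $Nq^{-c/k}$ in absolute value.
\end{cor}

For fixed $m$ and large $k$, Corollary~\ref{cor:point} replaces the exponent of order $1/k^2$ in~\eqref{eq:kerr} by one of order $1/k$.

We do not obtain the linear dependence on $m$ suggested by~\eqref{eq:necessary}, since our $C$ grows at least exponentially in $m$. Thus~\eqref{eq:kerr} is not superseded when $m$ is near $k^{1/2}$. Nor do we improve the minor arc estimates in Waring's problem, where $m$ may be of order $k$.

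\section{Preliminary results}
Throughout $q$ is prime, $N\le q$, and all polynomials in $X$ have degree less than $q$. We identify such a polynomial with its vector of coefficients. We write
$$S(f;N)=\frac1N\sum_{n=1}^Ne_q(f(n)),\qquad \cE_k(N,\delta)=\{f\in\cP_k:|S(f;N)|\ge q^{-\delta}\}.$$

The first lemma is a special case of Weyl's inequality~\cite[Lemma~2.4]{Va}, and the second is the argument of Mordell~\cite{Mo}.
\begin{lemma}
\label{lem:weyl}
If $f\in\F_q[X]$ has degree $d$ and $N\le q\le N^{d-1}$, then $|S(f;N)|\ll_d N^{-2^{-d}}$.
\end{lemma}

\begin{lemma}
\label{lem:mordell}
For $1\le J<q$ and any $f_0\in\F_q[X]$ we have
$$\sum_{f\in\cP_J}|S(f_0+f;N)|^{2J}\le J!\,(q/N)^J.$$
\end{lemma}
\begin{proof}
The left side is at most $q^JN^{-2J}$ times the number of solutions to~\eqref{eq:system} with $r=k=J$. By Newton's identities, the last $J$ variables in a solution are a permutation of the first $J$.
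\end{proof}

We call a finite family $(x_\alpha)_{\alpha\in A}$ of vectors over a field $\K$ \emph{$D$-separated} if for each $\alpha$ there is a polynomial $\phi_\alpha$ of total degree at most $D$ with $\phi_\alpha(x_\alpha)=1$ and $\phi_\alpha(x_{\alpha'})=0$ for $\alpha'\ne\alpha$. Equivalently, the matrix whose rows list the monomials of degree at most $D$ evaluated at the $x_\alpha$ has rank $|A|$. The members of such a family are distinct, and the property is preserved by extending the field or passing to a subfamily. We use three further facts.
\begin{itemize}
\item[(i)] A family is $D$-separated if its image under some linear map is.
\item[(ii)] A family whose coordinates are polynomials in some indeterminates is $D$-separated if it becomes so when the indeterminates are given values in an extension of $\K$. This is because a minor which is nonzero after a substitution was nonzero before it.
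\item[(iii)] A Cartesian product of $n$ families, each $D$-separated, is $nD$-separated.
\end{itemize}

\begin{lemma}
\label{lem:subset}
For $0<\gamma\le1$, every set $Y\subseteq\F_q^g$ has a $gq^\gamma$-separated subset with at least $|Y|^\gamma$ elements.
\end{lemma}
\begin{proof}
We induct on $g$, the case $g=0$ being trivial. Let $n_1\ge\dots\ge n_q\ge0$ be the sizes of the fibres of $Y$ over the first coordinate and let $B=\lceil q^\gamma\rceil$. We apply the induction hypothesis in each of the $B$ largest fibres, and separate these fibres from one another by Lagrange interpolation in degree $B-1\le q^\gamma$. It remains to check that
$$(n_1^\gamma+\dots+n_B^\gamma)^{1/\gamma}\ge n_1+\dots+n_q.$$
This is clear for vectors of the form $(1,\dots,1,0,\dots,0)$. The vector $(n_i)$ is a sum of such vectors, and the left side is superadditive by Minkowski's inequality.
\end{proof}

\begin{lemma}
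\label{lem:peel}
Let $D,D'$ be nonnegative integers and $z$ an indeterminate. If $(x_\alpha)$ is $D$-separated and $(y_\beta)$ is $D'$-separated in $\K^g$, then $(x_\alpha+zy_\beta)_{\alpha,\beta}$ is $((D+1)(D'+1)-1)$-separated.
\end{lemma}
\begin{proof}
Let $\phi_\alpha$ and $\psi_\beta$ be the separating polynomials. The values of
$$\phi_\alpha(x)^{D'+1}\psi_\beta\bigl((x-x_\alpha)/z\bigr)$$
at the points $x=x_{\alpha'}+zy_{\beta'}$ are polynomials in $z$, and at $z=0$ they form the identity matrix.
\end{proof}

\begin{lemma}
\label{lem:special}
Let $(x_\alpha(z))_{\alpha\in A}$ be a $D$-separated family whose coordinates are polynomials of total degree at most $d$ in $\K[z_1,\dots,z_n]$. Let $\cT\subseteq\K$ be finite and nonempty. There are sets $A_t\subseteq A$, for $t\in\cT^n$, such that $(x_\alpha(t))_{\alpha\in A_t}$ is $D$-separated and the mean of $|A\setminus A_t|/|A|$ is at most $dD/|\cT|$.
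\end{lemma}
\begin{proof}
Choose a nonsingular $|A|\times|A|$ submatrix of the matrix of monomials, and let $A_t$ index a maximal independent set of its rows at $z=t$. The determinant has degree at most $|A|dD$, and it vanishes at $t$ with multiplicity at least $|A\setminus A_t|$. By the Schwartz--Zippel lemma with multiplicities~\cite{DKSS}, the multiplicities of a nonzero polynomial $F$ at the points of $\cT^n$ sum to at most $|\cT|^{n-1}\deg F$.
\end{proof}

The next lemma says that a few derivatives at a generic point are enough to separate a small set of polynomials.
\begin{lemma}
\label{lem:jets}
Let $g,w\ge1$ and $2\le D\le q$ be integers. Let $Y\subseteq\F_q[X]$ be a $D_1$-separated set of polynomials of degree at most $g$, with $|Y|<D^w$. Then $Y$ can be partitioned into at most $wD$ classes, on each of which the vectors
$$\mathbf j(f)=\bigl(f(t),f'(t),\dots,f^{(w-1)}(t)\bigr)$$
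form a $3gwDD_1$-separated family over $\F_q(t)$.
\end{lemma}
\begin{proof}
Since $|Y|<D^w$, some nonzero $F_0\in\F_q(t)[y_0,\dots,y_{w-1}]$, of degree less than $D$ in each variable, vanishes at every $\mathbf j(f)$. Let $F_{i+1}$ be the partial derivative of $F_i$ with respect to the last variable occurring in $F_i$. As $D\le q$, this sequence reaches a nonzero element of $\F_q(t)$ in fewer than $wD$ steps. We classify $f$ according to the least $i$ with $F_{i+1}(\mathbf j(f))\ne0$.

Fix a class, write $F=F_i$ and $H=F_{i+1}$, and let $y_l$ be the last variable in $F$. On this class $F$ vanishes and $H$ does not. Define derivations of $\F_q(t)[y_0,\dots,y_l]$ by
$$L_0=\frac{\partial}{\partial t}+\sum_{j<l}y_{j+1}\frac{\partial}{\partial y_j},\qquad L=HL_0-(L_0F)\frac{\partial}{\partial y_l}.$$
Differentiating the identity $F(\mathbf j(f))=0$ shows that, after evaluation at $\mathbf j(f)$, we have $H\,dG/dt=LG$ for every polynomial $G$. Hence
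$$\frac{d}{dt}\,\frac{G}{H^{n}}=\frac{H\,LG-nG\,LH}{H^{n+2}}.$$
The operator $L$ raises degrees by at most $wD$. It follows that each of $f(t),\dots,f^{(g)}(t)$ is the value at $\mathbf j(f)$ of some $G/H^{2g}$, where $G$ is the same throughout the class and $\deg G\le 3gwD$. By Taylor's formula the same is true of each coefficient of $f$. We substitute these expressions into the polynomials which separate $Y$, and multiply by $H^{2g\lfloor D_1\rfloor}$ to clear denominators.
\end{proof}

We now describe the operation which enlarges sets of polynomials. Fix positive integers $\ell$, $N$ and $U<q$. Let $\omega=(u_i,h_i,h_i')_{i\le\ell}$ be chosen uniformly at random with $1\le u_i\le U$ and $1\le h_i,h_i'\le N$. For an integer $a\ge0$ and $f_1,\dots,f_\ell\in\cP_g$ put
$$\Phi_a=\Phi_a(f_1,\dots,f_\ell)=\sum_{i=1}^\ell u_i^a\bigl(f_i(h_i+u_iX)-f_i(h_i'+u_iX)\bigr).$$
A collection $\cC$ of nonempty subsets of $\cP_g$ is \emph{$(a,K,\beta)$-spreading} if each $E\in\cC$ carries a probability measure $\mu_E$ with the following property. Let $E_1,\dots,E_\ell\in\cC$ be arbitrary, and let the $f_i$ have laws $\mu_{E_i}$, independently of each other and of $\omega$. Then there is an event $\cG$ of probability at least $1-\beta$ such that
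$$\Pr(\cG\text{ and }\Phi_a=F\mid\omega)\le 1/K\qquad\text{for all $\omega$ and all $F\in\F_q[X]$.}$$
A single set $E$ is called spreading if $\{E\}$ is. The property persists when $\ell$ is increased, as we see by conditioning on the additional summands.

\begin{lemma}
\label{lem:amp}
Suppose $\cE_k(N,\delta)$ is $(0,K,\beta)$-spreading, that $V=\lfloor N/U^2\rfloor\ge1$, and that
$$3\ell\delta\le\eta\le1/2,\qquad q^\eta\ge64,\qquad U\ge8\ell q^{\eta},\qquad\beta\le q^{-\eta}/2.$$
Then $|\cE_k(V,\eta)|\ge Kq^{-2}$.
\end{lemma}
\begin{proof}
For $f\in\cE_k(N,\delta)$, $u\le U$ and $v\le V$ we have
$$\Bigl|\frac1N\sum_{h=1}^Ne_q(f(h+uv))\Bigr|\ge q^{-\delta}-\frac{2uv}N\ge q^{-\delta}\Bigl(1-\frac1{4\ell}\Bigr).$$
The average of $e_q(\Phi_0(v))$ over the $h_i$ and $h_i'$ is a product of $\ell$ squares of such quantities. Hence
$$\E\, S(\Phi_0;V)\ge q^{-2\ell\delta}/2\ge2q^{-\eta}.$$
So $|S(\Phi_0;V)|\ge q^{-\eta}$ with probability at least $q^{-\eta}$, and this happens together with $\cG$ with probability at least $q^{-\eta}/2$. Allowing for the constant term, it confines $\Phi_0$ to a set of $q|\cE_k(V,\eta)|$ polynomials. Therefore $q^{-\eta}/2\le q|\cE_k(V,\eta)|/K$.
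\end{proof}

Let $\pi_bf$ be the part of $f$ consisting of the terms of degree greater than $b$. Let $\cC(g,b,\sigma)$ be the collection of all $E\subseteq\cP_g$ with $|\pi_bE|\ge q^\sigma$. Taking uniform measures and the event $h_1\ne h_1'$, we see that
\begin{align}
\label{eq:trivial}
\cC(1,0,\sigma)\text{ is $(a,q^\sigma,1/N)$-spreading.}
\end{align}

\begin{lemma}
\label{lem:short}
Let $g>m$, $\rho>0$ and $N\ge q^{1/m}$. If $\ell$ and $q$ are sufficiently large in terms of $g,m,\rho$, then $\cC(g,g-1,\rho)$ is $(a,q^{g-m-1},2/q)$-spreading.
\end{lemma}
\begin{proof}
Let $\mu_E$ be uniform on at least $q^\rho$ members of $E$ with distinct coefficients of $X^g$. Let $\Psi$ be $\Phi_a$ reduced modulo $X^{g-m}$, and let $p_\omega$ be its law given $\omega$. With $\tilde f_i$ an independent copy of $f_i$, orthogonality gives
$$\E\,p_\omega(\Psi)=q^{m-g}\sum_{\xi\in\F_q^{g-m}}\prod_{i=1}^\ell\E\,\Bigl|S\Bigl(\sum_{0\le j<g-m}\frac{\xi_ju_i^{a+j}}{j!}(f_i-\tilde f_i)^{(j)};N\Bigr)\Bigr|^2.$$
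If $\xi\ne0$ and $f_i\ne\tilde f_i$, the polynomial inside has degree between $m+1$ and $g$. By Lemma~\ref{lem:weyl}, each factor with $\xi\ne0$ is therefore at most $q^{-\rho}+O_g(N^{-2^{-g}})$. So $\E\,p_\omega(\Psi)\le2q^{m-g}$ for large $\ell$ and $q$. We take for $\cG$ the event $p_\omega(\Psi)\le q^{m+1-g}$ and apply Markov's inequality.
\end{proof}

The following is our main lemma. It is important that $\ell$ is linear in $b/\sigma$ and that $\kappa$ does not depend on $\tau$.
\begin{lemma}
\label{lem:long}
Let $N\ge q^{1/m}$, $0<\tau\le1/(2m)$ and $U=\lceil q^\tau\rceil$, with $q$ sufficiently large in terms of $m$ and $\tau$. Suppose
$$2\le b<g,\qquad a+g\le q^{\tau/100},\qquad\sigma\ge\frac1{2m},\qquad\ell\ge\frac{\max(1,b/\sigma)}{\tau}.$$
Then $\cC(g,b,\sigma)$ is $(a,q^{\kappa b},q^{-\tau/3})$-spreading, where $\kappa=1/(512m^2)$.
\end{lemma}
\begin{proof}
Put $\gamma=\tau/(32m)$ and
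$$D=\lceil q^\gamma\rceil,\qquad w=\min(b,\lfloor4m\sigma\rfloor),\qquad n=\lfloor b/w\rfloor,\qquad R=\lfloor1/(m\tau)\rfloor.$$
Then $w\ge2$, $b/2\le nw\le b$ and $nR\le\ell$, so we may assume $\ell=nR$. We also have $D^w\le q^{2\gamma w}\le q^{\sigma\tau/4}$. By Lemma~\ref{lem:subset}, each $E\in\cC(g,b,\sigma)$ has a subset $Y$ with $D^w-1$ elements such that $(\pi_bf)_{f\in Y}$ is $gq^{\tau/4}$-separated. Let $\mu_E$ be uniform on $Y$, and let $Y_1,\dots,Y_\ell$ be any $\ell$ sets obtained in this way.

We divide the summands into $R$ groups of $n$. Consider the set $Y$ belonging to the $i$th summand of a group. As $(i-1)w+1\le b$, fact (i) shows that the derivatives $f^{((i-1)w+1)}$, for $f\in Y$, are $gq^{\tau/4}$-separated. We partition $Y$ by applying Lemma~\ref{lem:jets} to these derivatives. This divides $Y_1\times\dots\times Y_\ell$ into at most $(wD)^\ell$ product cells. We fix a cell and show that $\Phi_a$ is usually injective on most of it.

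First consider a single group, with summands numbered $1,\dots,n$. For indeterminates $\lambda_i,u_i,t_i$ let
$$Z=\sum_{i=1}^n\lambda_iu_i^af_i'(t_i+u_iX),$$
where each $f_i$ runs over its class. Substitute $u_i=z^{-2i}$ and $\lambda_i=z^{c_i}u_i^{-a}$, where $c_i=(i-1)(iw-1)$. The coefficient of $X^j$ becomes
$$\frac1{j!}\sum_{i=1}^nz^{c_i-2ij}f_i^{(j+1)}(t_i).$$
Since $c_{i+1}-c_i=2iw-1$, the $i$th exponent is strictly the smallest when $(i-1)w\le j<iw$. For each $j<nw$ we divide this coefficient by the lowest power of $z$, multiply by $j!$, and then set $z=0$. What remains is
$$\bigl(f_i^{((i-1)w+1)}(t_i),\dots,f_i^{(iw)}(t_i)\bigr)_{i\le n}.$$
By Lemma~\ref{lem:jets} and (iii), this family is $3g^3Dq^{\tau/4}$-separated. By (i) and (ii), the family $Z$ is therefore $D_2$-separated, where $D_2=\lfloor q^{\tau/2}\rfloor-1$.

We now give the $u_i$ values in $[1,U]$ and apply Lemma~\ref{lem:special} over the field generated by the $\lambda_i$ and $t_i$. In each group the family $Z$ stays $D_2$-separated after we discard a proportion of the tuples $(f_1,\dots,f_n)$ which is at most $(a+g)q^{-\tau/2}$ on average.

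Fix the $u_i$, and let $Z_1,\dots,Z_R$ be the families which remain. By Lemma~\ref{lem:peel}, the family $Z_1+z_2Z_2+\dots+z_RZ_R$ is separated in degree $(D_2+1)^R\le q^{1/(2m)}$. The factors $z_2,\dots,z_R$ can be absorbed into the $\lambda_i$, so by (ii) the same holds for $Z_1+\dots+Z_R$.

If we put $h_i=t_i+z\lambda_i$ and $h_i'=t_i$, then $\Phi_a/z$ is a polynomial in $z$ whose value at $z=0$ is $Z_1+\dots+Z_R$. Hence $\Phi_a$, with the $h_i$ and $h_i'$ as indeterminates, is $q^{1/(2m)}$-separated on the remaining part of the cell. We give the $h_i$ and $h_i'$ values in $[1,N]$ and apply Lemma~\ref{lem:special} again. This discards a further proportion which is at most $gq^{-1/(2m)}$ on average, and $\Phi_a$ is injective on what is left.

Let $\cG$ be the event that $(f_1,\dots,f_\ell)$ is not discarded from its cell. It fails with probability at most $(R+1)(a+g)q^{-\tau/2}\le q^{-\tau/3}$. Given $\omega$, each value of $\Phi_a$ is taken on $\cG$ at most once in each cell. So we may take
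$$K=\Bigl(\frac{D^w-1}{wD}\Bigr)^{nR}\ge q^{\gamma wnR/4}\ge q^{\kappa b},$$
where we used $wn\ge b/2$ and $R\ge1/(2m\tau)$.
\end{proof}

We next combine these estimates over different ranges of coefficients. By a \emph{window} we mean an interval of integers $W=(a,a+g]\subseteq(0,k]$. For $f\in\cP_k$, let $f_W\in\cP_g$ be the $a$th derivative of the part of $f$ with degrees in $W$. A \emph{section} of $E\subseteq\cP_k$ in $W$ is a nonempty set $\{f_W: f\in E,\ \pi_{a+g}f=F\}$ with $F$ fixed.

\begin{lemma}
\label{lem:chain}
Let $E\subseteq\cP_k$ be nonempty and let $(0,k]$ be partitioned into windows. Suppose that for each window $W=(a,a+g]$ the collection of sections of $E$ in $W$ is $(a,K_W,\beta)$-spreading. Then $E$ is $(0,\prod_WK_W,k\beta)$-spreading.
\end{lemma}
\begin{proof}
We choose each $f_i\in E$ one window at a time, from the highest degrees downwards, using the measures carried by the sections. The $a$th derivative of $\Phi_0(f_1,\dots,f_\ell)$ equals $\Phi_a((f_1)_W,\dots,(f_\ell)_W)$ plus a polynomial determined by $\omega$ and the coefficients above $W$.

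Given those coefficients, the hypothesis supplies an event $\cG_W$ of probability at least $1-\beta$. Given $\omega$ as well, the probability that $\cG_W$ holds and $\Phi_0^{(a)}=F^{(a)}$ is at most $1/K_W$. Neither condition involves the coefficients below $W$. We take $\cG=\bigcap_W\cG_W$ and multiply these conditional probabilities.
\end{proof}

A set $E\subseteq\cP_k$ is \emph{regular} with profile $\sigma_1,\dots,\sigma_k\in[0,1]$ if, for each $j$, the coefficient of $X^j$ takes exactly $q^{\sigma_j}$ values on every nonempty fibre of $\pi_j$ in $E$. We write $\sigma(W)=\sum_{j\in W}\sigma_j$. For $0\le b<g$, the sections of such a set in $(a,a+g]$ belong to $\cC(g,b,\sigma((a+b,a+g]))$.

\begin{lemma}
\label{lem:regular}
Every nonempty $E\subseteq\cP_k$ has a regular subset with at least $|E|(1+\log q)^{-k}$ elements.
\end{lemma}
\begin{proof}
We treat $j=1,\dots,k$ in turn. Let $n_B$ be the number of fibres of $\pi_j$ on which the coefficient of $X^j$ takes at least $B$ values. Some $B\le q$ has $Bn_B\ge(n_1+\dots+n_q)/(1+\log q)$. We keep $B$ values in each of these $n_B$ fibres and discard everything else. This removes only whole fibres of $\pi_{j-1}$, which have equal size by the earlier steps, so we lose a factor of at most $1+\log q$.
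\end{proof}

\section{Proof of Theorem~\ref{thm:moment}}
We first show that a substantial set of large values can always be enlarged.
\begin{lemma}
\label{lem:growth}
Let $0<\eps\le1$ and $\nu=\kappa\eps/(10^4m)$, with $\kappa$ as in Lemma~\ref{lem:long}. Let $0<\tau\le1/(2m)$ and $U=\lceil q^\tau\rceil$. Suppose $\ell$ and $k$ are sufficiently large in terms of $m,\eps,\tau$, and that
$$k\le q^{\tau/100},\qquad N\ge q^{1/m},\qquad\delta\le1/(8m),\qquad|\cE_k(N,\delta)|\ge q^{\eps k}.$$
Then $\cE_k(N,\delta)$ is $(0,q^{\nu k}|\cE_k(N,\delta)|,q^{-\tau/4})$-spreading.
\end{lemma}
\begin{proof}
Since $q$ is large, Lemma~\ref{lem:regular} gives a regular subset $E$ of $\cE_k(N,\delta)$ with $|E|\ge q^{-\nu k}|\cE_k(N,\delta)|$. With $J=\lfloor\eps k/4\rfloor$, its profile satisfies
\begin{align}
\label{eq:profile}
\sigma((J,k])\ge\eps k/2,\qquad\sigma((0,J])\le\Bigl(1-\frac1{2m}\Bigr)J.
\end{align}
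The second inequality holds because Lemma~\ref{lem:mordell} bounds each fibre of $\pi_J$ in $E$ by $(Jq^{1+2\delta}/N)^J$.

Put $\rho=\min(\eps/2,\kappa/8)$ and $T=\lceil16m^2/\rho\rceil$. We place $\lfloor J/T\rfloor$ disjoint blocks of length $T$ in $(0,J]$, and call a block $B$ \emph{light} if $\sigma(B)\le(1-1/(4m))T$. By~\eqref{eq:profile} the other blocks have total length at most $(1-1/(4m))J$. So the light blocks have total length at least $J/(4m)-T\ge J/(8m)$.

Let $(a-T,a]$ be a light block, and let $g\ge1$ be least such that $\sigma((a,a+g])\ge\rho g$. By~\eqref{eq:profile} such a $g\le k-a$ exists. Minimality gives
\begin{align}
\label{eq:stop}
\sigma((a,a+g])\le\rho g+1,\qquad\sigma((a+b,a+g])\ge\rho(g-b)\quad(0\le b<g).
\end{align}
We claim that $W^*=(a-T,a+g]$ contains a window $W$ whose sections are spreading, in the sense of Lemma~\ref{lem:chain}, with $\beta=q^{-\tau/3}$ and
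\begin{align}
\label{eq:gain}
\log_qK_W\ge\sigma(W)+\kappa|W^*|/24.
\end{align}

If $g<T$ we take $W=W^*$. By~\eqref{eq:stop} we have $\sigma_{a+g}\ge\rho$, so Lemma~\ref{lem:short} gives $\log_qK_W=T+g-m-1$. Since the block is light, this exceeds $\sigma(W)$ by at least
$$T/(4m)-m-1\ge T/(8m)\ge|W^*|/(16m).$$

If $g\ge T$ we take $W=(a,a+g]$ and $b=\lfloor g/2\rfloor$. By~\eqref{eq:stop} the sections lie in $\cC(g,b,\rho g/2)$. For $\ell\ge1/(\rho\tau)$, Lemma~\ref{lem:long} gives $\log_qK_W\ge\kappa g/3$, whereas $\sigma(W)\le2\rho g\le\kappa g/4$. As $|W^*|\le2g$, this proves~\eqref{eq:gain}.

The intervals $W^*$ cover the light blocks. By the Vitali covering lemma, some disjoint subfamily has total length at least $J/(24m)$. We use the corresponding windows $W$, and cover the rest of $(0,k]$ by windows of length one, to which~\eqref{eq:trivial} applies. By Lemma~\ref{lem:chain}, the set $E$ is $(0,K,kq^{-\tau/3})$-spreading with
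$$K\ge q^{\kappa J/(576m)}|E|\ge q^{2\nu k}|E|,$$
and the same is then true of $\cE_k(N,\delta)$.
\end{proof}

In what follows, note that a condition $2\le k\le q^c$ with $c$ small forces $q$ to be large.
\begin{lemma}
\label{lem:weak}
For every $m\ge1$ and $0<\eps\le1$ there are $\eta,c,k_0>0$ such that $|\cE_k(N,\eta)|<q^{\eps k}$ whenever $N\ge q^{1/m}$ and $k_0\le k\le q^c$.
\end{lemma}
\begin{proof}
We use Lemma~\ref{lem:growth} with $2m$ in place of $m$. With $\nu$ as there, let $I=\lceil2/\nu\rceil$ and $\tau=1/(6mI)$, and fix an admissible $\ell$. For $0\le i\le I$ define
$$\eta_i=(3\ell)^{i-I}\tau/8,\qquad N_0=N,\qquad N_{i+1}=\lfloor N_i/U^2\rfloor.$$
Then $N_i\ge Nq^{-3\tau i}\ge q^{1/(2m)}$ for $i\le I$. Suppose $|\cE_k(N,\eta_0)|\ge q^{\eps k}$. Lemmas~\ref{lem:growth} and~\ref{lem:amp} give successively, for $0\le i<I$,
$$|\cE_k(N_{i+1},\eta_{i+1})|\ge q^{\nu k-2}|\cE_k(N_i,\eta_i)|\ge q^{\nu k/2}|\cE_k(N_i,\eta_i)|.$$
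Hence $|\cE_k(N_I,\eta_I)|>q^k=|\cP_k|$, which is impossible.
\end{proof}

A second application of Lemma~\ref{lem:long}, now with $\ell$ unbounded, gives an estimate which is linear in $\delta$.
\begin{lemma}
\label{lem:linear}
For every $m\ge1$ there are $C_1\ge1$, $c>0$ and $k_0\ge8$ with the following property. Let $N\ge q^{1/m}$, $k_0\le k\le q^c$, $b=\lfloor k/4\rfloor$ and $\delta>0$. If $|\pi_b\cE_k(N,\delta)|=q^\sigma$ with $\sigma\ge1/(2m)$, then $\sigma\le C_1k\delta$.
\end{lemma}
\begin{proof}
Let $\tau=1/(6m)$, $U=\lceil q^\tau\rceil$ and $\ell=\lceil6mk/\sigma\rceil$. Since $\sigma\le k$, we have $\ell\le12mk/\sigma\le24m^2k$. By Lemma~\ref{lem:long}, the set $\cE_k(N,\delta)$ is $(0,q^{\kappa b},q^{-\tau/3})$-spreading.

Let $\eta$ be given by Lemma~\ref{lem:weak} for $2m$ and $\eps=\kappa/8$. We may assume $\eta\le\tau/8$. If $3\ell\delta\le\eta$, then Lemma~\ref{lem:amp} gives
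$$|\cE_k(V,\eta)|\ge q^{\kappa b-2}\ge q^{\kappa k/8}$$
with $V\ge q^{1/(2m)}$, contrary to Lemma~\ref{lem:weak}. Hence $\eta<3\ell\delta\le36mk\delta/\sigma$.
\end{proof}

We can now prove Theorem~\ref{thm:moment}. From here on $N\ge q^{1/m}$, all constants depend only on $m$, and $q$ is large. The map $f(X)\mapsto f(X+M)-f(M)$ permutes the elements of $\cP_k$ of each degree, so we may assume $M=0$.

We first show that for some $c_1>0$,
\begin{align}
\label{eq:point}
|S(f;N)|<q^{-c_1/d}\qquad\text{whenever } m<d=\deg f\le q^c.
\end{align}
For $d<k_0$ this follows from Lemma~\ref{lem:weyl}. Let $d\ge k_0$ and suppose $|S(f;N)|\ge q^{-\delta}$ with $\delta=1/(8mC_1d)$. For $0\le h\le q^{1/(2m)}$, replacing $f$ by $f(X+h)-f(h)$ changes $|S(f;N)|$ by at most $2q^{-1/(2m)}$. On the other hand
$$q^{-\delta}-q^{-2\delta}\ge\delta q^{-2\delta}\gg q^{-c-1/(4m)}.$$
So if $c$ is small, all these polynomials lie in $\cE_d(N,2\delta)$. Their coefficients of $X^{d-1}$ are distinct, so Lemma~\ref{lem:linear} gives $1/(2m)\le2C_1d\delta=1/(4m)$. This contradiction proves~\eqref{eq:point}.

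Next we show by induction on $k$ that, for a sufficiently large $C_2$,
\begin{align}
\label{eq:large}
|\cE_k(N,\delta)|\le q^{m+C_2k\delta}\qquad(1\le k\le q^c,\ \delta>0).
\end{align}
If $k\delta\le c_1$ then $\cE_k(N,\delta)\subseteq\cP_m$ by~\eqref{eq:point}. If $k\delta>c_1$ and $k<k_0$, the trivial bound $q^k$ suffices.

In the remaining case let $b=\lfloor k/4\rfloor$ and $\Delta=q^{-\delta}$, and let $Y$ be a fibre of $\pi_b$ in $\cE_k(N,\delta)$. For suitable $\theta_f$ with $|\theta_f|=1$, the Cauchy--Schwarz inequality gives
$$\Delta^2|Y|^2\le\frac1N\sum_{n=1}^N\Bigl|\sum_{f\in Y}\theta_fe_q(f(n))\Bigr|^2\le\sum_{f,\tilde f\in Y}|S(f-\tilde f;N)|.$$
Hence $f-\tilde f\in\cE_b(N,3\delta)$ for a proportion at least $(\Delta^2-\Delta^3)/(1-\Delta^3)\ge\Delta^2/3$ of the pairs, and so $|Y|\le3q^{2\delta}|\cE_b(N,3\delta)|$. By Lemma~\ref{lem:linear} there are at most $q^{1+C_1k\delta}$ fibres. The induction hypothesis now gives
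$$\log_q|\cE_k(N,\delta)|\le m+2+2\delta+C_1k\delta+\tfrac34C_2k\delta.$$
Since $k\delta>c_1$, this proves~\eqref{eq:large} provided $C_2\ge4(C_1+2+2/c_1)$.

Finally, by~\eqref{eq:point}, every $f\in\cP_k$ with $\deg f>m$ and $S(f;N)\ne0$ satisfies
$$q^{-(i+1)c_1/k}\le|S(f;N)|<q^{-ic_1/k}$$
for some integer $i\ge1$. If $s/k$ is sufficiently large, then~\eqref{eq:large} gives
$$\sum_{\substack{f\in\cP_k\\ \deg f>m}}|S(f;N)|^s\le\sum_{i\ge1}q^{m+(i+1)c_1C_2-ic_1s/k}\le\sum_{i\ge1}q^{-ic_1s/(2k)}\le q^{-c_1s/(4k)}.$$
Taking $c\le c_1/4$ completes the proof. \qed

\section{Proof of Theorem~\ref{thm:main} and the corollaries}
We enlarge $C$ so that $Cc\ge1$ and $C\ge m+1$. By orthogonality,
$$J_{r,k}(N;q)=\frac{N^{2r}}{q^k}\sum_{f\in\cP_k}|S(f;N)|^{2r}.$$
The polynomials in $\cP_m$ contribute exactly $q^{m-k}J_{r,m}(N;q)$, which is at least $N^{2r}q^{-k}$. By Theorem~\ref{thm:moment} the others contribute at most $N^{2r}q^{-k-1}$. This proves the first assertion of Theorem~\ref{thm:main}.

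Let $r_0=m(m+1)/2+1$, so that $r_0\le r$. By Vinogradov's mean value theorem~\cite[Section~5]{BDG}, the system of equations corresponding to~\eqref{eq:system}, with degree $m$ and $2r_0$ variables, has $O_m(N^{2r_0-m(m+1)/2})$ solutions. By orthogonality the same bound holds for the inhomogeneous system. As in~\cite[Lemma~3]{Ke}, we sum over the $O_m(1+N^j/q)$ multiples of $q$ which can occur in the $j$th congruence. This gives
$$\frac{J_{r,m}(N;q)}{N^{2r}}\le\frac{J_{r_0,m}(N;q)}{N^{2r_0}}\ll_m\prod_{j=1}^m\min(N^j,q)^{-1},$$
and~\eqref{eq:goal} follows because $N^j\ge q$ for $j>m$.

For Corollary~\ref{cor:HK} we detect the $k-m$ congruences by additive characters. The trivial character contributes $N^sq^{m-k}$. The other characters correspond to distinct polynomials of degree greater than $m$, so by Theorem~\ref{thm:moment} they contribute at most $N^sq^{m-k-1}$. Corollary~\ref{cor:point} follows by keeping a single term in Theorem~\ref{thm:moment}. \qed

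\end{document}
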